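\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem*{conjecture}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\oS}{\overline{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
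\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}

\title[Unlikely Intersections in Families of Commutative Groups]{Unlikely Intersections of Curves with Subgroups in Families of Commutative Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11G50, 11J86, 11U09, 14L15}
\keywords{Unlikely intersections, Zilber--Pink conjecture, semiabelian schemes, vector extensions, Ribet sections}

\begin{document}

\begin{abstract}
Let $\cG$ be a family of connected commutative algebraic groups over a curve defined over $\QQ$, with no quotient $\Ga$, and let $s$ be a section generating the generic fibre. We determine exactly when infinitely many values of $s$ lie in subgroups of codimension at least $2$ whose abelian part comes from the generic fibre. This happens only in the presence of certain Ribet sections. The family may have any dimension, and its toric and additive extensions may vary arbitrarily. The result extends the theorem of Barroero, K\"uhne and Schmidt from a fixed semiabelian variety to such families, and that of Barroero and Capuano from abelian schemes to their extensions.
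\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth irreducible curve over $\QQ$, let $\cG\to S$ be a smooth commutative group scheme of finite type with connected fibres, and let $s\in\cG(S)$. We say that $s$ \emph{generates} $\cG$ if it lies in no proper algebraic subgroup of the geometric generic fibre. Only one parameter is available, so $s(t)$ should rarely fall into a subgroup of $\cG_t$ of codimension $2$. The following is the case of curves of \cite[Conjecture 6.1]{Pink}, a relative counterpart of Zilber's conjecture \cite{Zilber}.

\begin{conjecture}[Pink]
If $\cG$ is semiabelian and $s$ generates $\cG$, then $s(t)$ lies in an algebraic subgroup of $\cG_t$ of codimension at least $2$ for only finitely many $t$.
\end{conjecture}

For constant families this is known. The toric case is due to Maurin \cite{Maurin}, after Bombieri, Masser and Zannier \cite{BMZ}. The abelian case is due to Habegger and Pila \cite{HP}, and the general case to Barroero, K\"uhne and Schmidt \cite{BKS}. For abelian schemes, Masser and Zannier treated torsion values in a series of papers ending with \cite{MZ}, and Barroero and Capuano \cite{BC20} treated all flat subgroup schemes. Products of elliptic families with tori appear in \cite{BC17}.

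For varying extensions the conjecture is false as stated. Bertrand \cite{Bertrand} found a counterexample built from the points of Jacquinot and Ribet \cite{JR}. It is compatible with the Zilber--Pink conjecture for mixed Shimura varieties \cite{BE}. Bertrand, Masser, Pillay and Zannier \cite{BMPZ} showed that there are no other counterexamples of relative dimension $2$; see also \cite{BS}. Schmidt \cite{Schmidt} settled the corresponding problem for extensions of elliptic schemes by $\Ga$. In relative dimension $2$, however, all subgroups of codimension $2$ are finite. Recent preprints deal with subvarieties of any dimension in abelian varieties \cite{OpenAI} and, under geometric conditions, in abelian schemes \cite{BCGT}. Others concern fixed complex semiabelian varieties \cite{DO} and torsion points in semiabelian schemes \cite{ND}.

In this article we allow arbitrary extensions and subgroups of any dimension. We may remove finitely many points from $S$ and pass to a finite cover. We therefore assume that $S$ is affine, that there is an exact sequence
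\[
0\longrightarrow T\times V\longrightarrow\cG\longrightarrow\cA\longrightarrow0
\]
with $T=\Gm^n$, $V$ a vector group and $\cA$ an abelian scheme, and that all endomorphisms of the geometric generic fibre of $\cA$ are defined over $S$. Let $\cG^{[2]}$ be the union, over all $t\in S(\QQ)$, of the algebraic subgroups $H\subseteq\cG_t$ of codimension at least $2$ such that the image of $H^0$ in $\cA_t$ is a fibre of an abelian subscheme of $\cA$. It contains every flat subgroup scheme of codimension at least $2$. It also contains the non-flat subgroups that appear when the extension class acquires a relation.

Some terminology is needed to describe the exceptions. Let $L$ be a symmetric line bundle on an abelian scheme $\cZ$, rigidified along the zero section. Let $z$ be a section of $\cZ$ and $x$ a trivialization of $z^*L$. Suppose that a multiple $mz$, $m\geq1$, lies in an abelian subscheme $\cZ'$ on which $L^{\otimes2}$ is trivial. As $[m]^*L=L^{\otimes m^2}$, the power $x^{\otimes2m^2}$ is a trivialization of the trivial bundle $(mz)^*L^{\otimes2}$, that is, a unit on the base. If this unit is a root of unity, we say that $x$ is \emph{torsion along} $\cZ'$. We use this notion both over $S$ and over a point.

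Let $p\in\cA(S)$ be the image of $s$, and $\cP$ the Poincar\'e bundle on $\cA\times_S\cA^\vee$. Pushing out $\cG/V$ along a character $\chi$ of $T$ gives an extension $\cG_\chi$ of $\cA$ by $\Gm$, with a class $q_\chi\in\cA^\vee(S)$. The image $s_\chi$ of $s$ in $\cG_\chi$ is a trivialization of $(p,q_\chi)^*\cP$. For an abelian subscheme $\cB\subseteq\cA$ we put $\cB^\perp=(\cA/\cB)^\vee\subseteq\cA^\vee$. We call $s$ \emph{exceptional} if there exist a character $\chi\neq0$, an element $\alpha\in\Hom(\cA,\cA^\vee)\otimes\Q$ with $\alpha^\vee=-\alpha$, and an abelian subscheme $\cB\subset\cA$ of codimension $1$ with the following properties.
\begin{enumerate}
\item[(E1)] $s_\chi$ is torsion along the graph of $\alpha$. (This is the Ribet condition. It includes the requirement that $q_\chi=\alpha(p)$ up to torsion.)
\item[(E2)] $\alpha(\cB)\subseteq\cB^\perp$.
\item[(E3)] The image of $p$ in $\cA/\cB$ does not become a constant section of a constant elliptic scheme on any finite cover of $S$.
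\end{enumerate}

\begin{thm}\label{mainthm}
Suppose that the generic fibre of $\cG$ has no quotient isomorphic to $\Ga$ and that $s$ generates $\cG$. Then the set of $t\in S(\QQ)$ with $s(t)\in\cG^{[2]}$ is finite if and only if $s$ is not exceptional.
\end{thm}

The first hypothesis only rules out a direct factor $\Ga$, which can produce continuous families of subgroups.

If $\cG$ is constant and $s$ generates it, then $s$ is never exceptional. To see this, let $\cA_0$ be the smallest abelian subscheme modulo which $p$ is constant. Since $q_\chi$ is constant, $\alpha$ kills $\cA_0$. By (E3) we have $\cA_0+\cB=\cA$, so (E2) and antisymmetry give $\alpha=0$. Then (E1) puts $s$ in a proper subgroup. Hence Theorem \ref{mainthm} contains the main result of \cite{BKS}.

The multiplicative part of the theorem follows from a statement about torus torsors over abelian schemes, which has no exceptions. Let $\cZ\to S$ be an abelian scheme whose geometric generic endomorphisms are defined over $S$, and let $z\in\cZ(S)$ generate it. Let $L_1,\dots,L_n$ be symmetric rigidified line bundles on $\cZ$, and let $x_i$ be a trivialization of $z^*L_i$. For $\chi\in\Z^n$ put
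\[
L_\chi=\bigotimes_iL_i^{\otimes\chi_i},\qquad x_\chi=\bigotimes_ix_i^{\otimes\chi_i}.
\]
For $t\in S(\QQ)$, let $\cZ^{(t)}$ be the smallest abelian subscheme containing a positive multiple of $z(t)$. Let $M^{(t)}$ be the group of $\chi$ for which $x_\chi(t)$ is torsion along the fibre of $\cZ^{(t)}$. It contains the group $M^{\mathrm{gen}}$ of $\chi$ for which $x_\chi$ is torsion along $\cZ$.

\begin{thm}\label{torsorthm}
For all but finitely many $t\in S(\QQ)$ we have
\[
\codim\cZ^{(t)}+\rk\bigl(M^{(t)}/M^{\mathrm{gen}}\bigr)\leq1 .
\]
\end{thm}

At sufficiently high level, a mixed Shimura variety is a torus torsor over an abelian scheme over a pure Shimura variety. Theorem \ref{torsorthm} is the part of the Zilber--Pink problem for curves in which no condition is imposed on the pure base.

For the additive part, we write $\cZ^\natural$ for the universal vector extension of $\cZ$, and $\phi^\natural$ for the unique lift of a homomorphism $\phi$.

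\begin{thm}\label{addthm}
Let $\tilde z\in\cZ^\natural(S)$ be a lift of $z$. There are only finitely many $t\in S(\QQ)$ such that $\phi^\natural(\tilde z(t))=0$ for some homomorphism $\phi$ from $\cZ$ onto a non-zero abelian scheme over $S$.
\end{thm}

These results fall short of a complete answer to Pink's question in two respects. They concern curves over $\QQ$ only. They also say nothing about abelian subvarieties of $\cA_t$ that do not extend over $S$, a problem which is already present for abelian schemes.

The proof starts from the observation that \cite{BC20} and \cite{Maurin} leave only one configuration. It consists of one relation on an elliptic quotient and one multiplicative or additive relation lying above it. Three points then require an argument.

First, the multiplicative relation need not come from a quotient of $\cG$. We rewrite it in terms of the Poincar\'e bundle of the elliptic quotient. This treats flat and non-flat subgroups in the same way.

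Second, Silverman's height bound is not available when the elliptic quotient is constant. The method of \cite{BKS} subtracts Galois conjugates, which in our setting lie in different groups. We show instead that a zero or pole of the second relation makes $t$ almost integral with respect to a boundary point. Linear forms in elliptic logarithms then bound its height, as in the approach of Lang and Masser to Siegel's theorem. If there is no zero or pole, a computation in the Jacobian of $S$ gives either a height bound or a Ribet section. Thus \cite{BKS} is recovered from the toric and abelian cases, without the bounded height theorem for semiabelian varieties.

Third, we bound the degree of $t$ by the Pila--Zannier strategy, in the form used in \cite{HP} and \cite{BKS}. The functional transcendence comes from the centre of a Heisenberg group, as it does in \cite{BMPZ}.

Masser and Zannier discovered that such theorems control polynomial Pell equations. For the equation $A^2-DB^2=F$, square-free $D$ are studied in \cite{BC20}, and \cite{BKS} gives an example with a double root and a constant generalized Jacobian. We can now let the generalized Jacobian vary and allow roots of any multiplicity. Let $D=D_1^2D_0$ and $F$ be coprime polynomials in $\QQ(S)[X]$, with $D_0$ square-free of degree $4$. Let $E$ be the Jacobian of $Y^2=D_0(X)$ over an algebraic closure of $\QQ(S)$. If $a\in\mathbb P^1$ is not a root of $D_0$, let $[a]\in E$ be the difference of the two points above $a$, taken in either order.

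\begin{cor}\label{pell}
Suppose that $\End(E)=\Z$, and that $[\infty]$ and the classes $[a]$ of the distinct roots of $F$ are linearly independent. Suppose also that $D$ has either a root of multiplicity at least $3$, or a double root $a_0$ with $[a_0]$ of infinite order. Then there are only finitely many $t\in S(\QQ)$ for which $A^2-D_tB^2=F_t$ has a solution $A,B\in\QQ[X]$ with $B\neq0$.
\end{cor}

For example,
\[
A^2-X^3(X^3+X+t)B^2=X-1
\]
is solvable for only finitely many $t\in\QQ$. Here $x=t/X$, $y=tY/X^2$ gives the non-isotrivial curve $y^2=x^3+x^2+t^2$. The classes $[\infty]$ and $[1]$ are the doubles of $P_1=(0,t)$ and $P_2=(t,t\sqrt{t+2})$. The non-zero sections $4P_1$ and $2P_2$ meet the zero section, at $t=0$ and $t=-2$ respectively, so they have infinite order. They are independent because changing the sign of $\sqrt{t+2}$ fixes $P_1$ and negates $P_2$.

\section{Preliminaries}

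\subsection{The toric and abelian cases}

We use the following two theorems.

\begin{thm}[Maurin \cite{Maurin}]\label{maurin}
Let $f_1,\dots,f_k$ be multiplicatively independent units on $S$. Their values satisfy two independent multiplicative relations at only finitely many points of $S(\QQ)$.
\end{thm}

\begin{thm}[{Barroero--Capuano \cite[Theorem 1.1]{BC20}, Habegger--Pila \cite{HP}}]\label{bc}
A section that generates an abelian scheme over $S$ meets the union of the flat subgroup schemes of codimension at least $2$ in a finite set. In other words, $\codim\cZ^{(t)}\leq1$ for all but finitely many $t$.
\end{thm}

\subsection{Rigidified line bundles}

An isomorphism between rigidified line bundles on an abelian scheme is unique if it exists. All diagrams of such isomorphisms therefore commute, and we treat them as identifications.

In particular, being torsion along $\cZ'$ does not depend on the multiple $mz$ used to define it. Suppose that $\cZ''\subseteq\cZ'$ both contain a multiple of $z$ and that $L^{\otimes2}$ is trivial on $\cZ'$. Then $x$ is torsion along $\cZ'$ if and only if it is torsion along $\cZ''$.

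We write $\lambda_L\colon\cZ\to\cZ^\vee$ for the homomorphism attached to $L$. For symmetric $L$, the bundle $L^{\otimes2}$ is trivial if and only if $\lambda_L=0$. This can be checked on a single fibre.

\begin{lem}\label{splitting}
Let $B\subseteq A$ be abelian varieties over $\QQ$, and let $G$ be an extension of $A$ by $\Gm$ with class $q$. The extension splits over $B$ if and only if $q\in B^\perp$, and the splitting $\sigma\colon B\to G$ is then unique. In that case, a point $x\in G$ above $a\in A$, viewed as a trivialization of $\cP_{(a,q)}$, is torsion along $B\times B^\perp$ if and only if a positive multiple of $x$ lies in $\sigma(B)$.
\end{lem}

\begin{proof}
The group $B^\perp$ is the kernel of $A^\vee\to B^\vee$, and every morphism $B\to\Gm$ is constant. This gives the first assertion.

The bundle $\cP$ is trivial on $B\times B^\perp$. Restricted to $B\times\{q\}$, its trivialization is a section of $G$ over $B$ through the neutral element, so it equals $\sigma$. Both conditions on $x$ require that $ma\in B$ for some $m\geq1$. In the group $G$, the point $mx$ then differs from $\sigma(ma)$ by some $\zeta\in\Gm$. The unit in the definition of being torsion along $B\times B^\perp$ is $\zeta^{2m}$. So both conditions say that $\zeta$ is a root of unity.
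\end{proof}

\subsection{Elliptic quotients}\label{setup}

From here to the end of Section \ref{counting}, we keep the data of Theorems \ref{torsorthm} and \ref{addthm} and assume that
\begin{equation}\label{noribet}
M^{\mathrm{gen}}=0 .
\end{equation}
We fix an elliptic scheme $\cE\to S$ that is either non-isotrivial or constant. In the constant case we write $\cE=E\times S$. We identify $\cE$ with its dual and write $\cP_\cE$ for its Poincar\'e bundle.

Let $\Gamma=\Hom(\cZ,\cE)$, with a $\Z$-basis $\phi_1,\dots,\phi_r$, and put $R_i=\phi_i(z)$. Since $z$ generates $\cZ$, the section $\phi(z)$ has infinite order whenever $\phi\neq0$. Let
\[
\Gamma_t=\{\phi\in\Gamma:\phi(z(t))=0\}.
\]
For $\beta=\sum\beta_{ij}\,\phi_i\otimes\phi_j\in\Gamma\otimes_\Z\Gamma$, put $\cP_\beta=\bigotimes(\phi_i,\phi_j)^*\cP_\cE^{\otimes\beta_{ij}}$. By bilinearity, $\cP_{\phi\otimes\psi}=(\phi,\psi)^*\cP_\cE$. The homomorphism attached to this bundle is
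\begin{equation}\label{class}
\phi^\vee\psi+\psi^\vee\phi .
\end{equation}
Consider the lattice
\[
\Xi=\{(\chi,\beta)\in\Z^n\times(\Gamma\otimes\Gamma):L_\chi\cong\cP_\beta\}.
\]
For $\xi=(\chi,\beta)\in\Xi$, we write $x_\xi$ for $x_\chi$ regarded as a trivialization of $z^*\cP_\beta$. If $\beta=\phi\otimes\psi$ with $\phi\in\Gamma_t$, then $x_\xi(t)$ lies in a fibre of $\cP_\cE$ over $\{0\}\times\cE_t$. The bundle is trivial there, so $x_\xi(t)$ is a non-zero algebraic number.

\begin{lem}\label{factor}
Let $\phi\in\Gamma_t$ be non-zero, and put $\cZ'=(\ker\phi)^0$.
\begin{enumerate}
\item[(a)] If $L_\chi^{\otimes2}$ is trivial on $\cZ'$, then $(k\chi,\phi\otimes\psi)\in\Xi$ for some $k\geq1$ and $\psi\in\Gamma$.
\item[(b)] Let $\xi=(\chi,\phi\otimes\psi)\in\Xi$. Then $x_\chi(t)$ is torsion along $\cZ'_t$ if and only if the number $x_\xi(t)$ is a root of unity.
\end{enumerate}
\end{lem}

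\begin{proof}
(a) Up to isogeny, $\cZ=\cZ'\times\cE$ and $\phi$ is the second projection. By assumption,
\[
\lambda_{L_\chi}=\begin{pmatrix}0&\rho^\vee\\ \rho&e\end{pmatrix},\qquad\rho\in\Hom(\cZ',\cE)\otimes\Q,\quad e\in\Q .
\]
This is \eqref{class} for $\psi=(\rho,e/2)$. It remains to clear denominators and to multiply by $2$.

(b) Choose $m$ with $mz(t)\in\cZ'$. The trivialization of $\cP_{\phi\otimes\psi}$ on $\cZ'$ is pulled back from that of $\cP_\cE$ on $\{0\}\times\cE$. The latter is compatible with $[m]^*\cP_\cE=\cP_\cE^{\otimes m^2}$. So the unit in question is $x_\xi(t)^{2m^2}$.
\end{proof}

Let $t\in S(\QQ)$ satisfy $\Gamma_t\neq0$. We say that $t$ is
\begin{itemize}
\item \emph{multiplicative} if, for each non-zero $\phi\in\Gamma_t$, there is $\xi=(\chi,\phi\otimes\psi)\in\Xi$ with $\chi\neq0$ and $x_\xi(t)=1$;
\item \emph{additive} if $\phi^\natural(\tilde z(t))=0$ for each $\phi\in\Gamma_t$.
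\end{itemize}
Sections \ref{heights} and \ref{counting} are devoted to the following statement.

\begin{prop}\label{key}
There are only finitely many multiplicative or additive points.
\end{prop}

\subsection{Heights}

Let $\oS$ be the smooth completion of $S$. Fix a number field $\KK\subset\C$ over which the above data, the elements of $\Gamma$ and the points of $\oS\setminus S$ are defined. Let $h\geq1$ be a Weil height on $\oS$ attached to a divisor of degree $1$, and put $d(t)=[\KK(t):\KK]$.

Each lattice carries the maximum norm $|\cdot|$ with respect to a fixed basis. Implied constants, and the exponent $\kappa$, depend only on the fixed data. The value of $\kappa$ may change from line to line. Sums over places $\nu$ carry the usual weights $n_\nu$ of the absolute height.

For $\fc\in\oS\setminus S$, choose a local parameter $y_\fc$ and non-negative local heights $\lambda_{\fc,\nu}$. Then
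\begin{equation}\label{weil}
h(t)\ll1+\sum_\nu n_\nu\lambda_{\fc,\nu}(t).
\end{equation}

At each place, $\cP_\cE$ carries the canonical metric on every fibre. It makes the identifications above isometric, and the trivialization along $\{0\}\times\cE$ has norm $1$. The function $g_{\xi,\nu}(t)=-\log\|x_\xi(t)\|_\nu$ is additive in $\xi$, and
\begin{equation}\label{norms}
\sum_\nu n_\nu|g_{\xi,\nu}(t)|\ll|\xi|\,h(t).
\end{equation}
It suffices to check this on a basis of $\Xi$. With a metric coming from a projective model, it is the usual bound for a function without zeros or poles on $S$. On the fibre over $t$, the isomorphism $[2]^*\cP_\cE=\cP_\cE^{\otimes4}$ changes the logarithm of that metric by $O(\sum_\fc\lambda_{\fc,\nu}(t))$, plus a constant that vanishes for almost all $\nu$. Tate's telescoping sum gives the same bound for the difference between the two metrics; compare \cite[\S3]{CS}.

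\begin{lem}\label{smallrelation}
If $\Gamma_t\neq0$, then $\Gamma_t$ contains some $\phi\neq0$ with $|\phi|\ll(d(t)h(t))^\kappa$.
\end{lem}

\begin{proof}
The height of $\cE_t$ and the N\'eron--Tate heights of the $R_i(t)$ are $\ll h(t)$. By \cite{Masser89}, the order of the torsion subgroup of $\cE_t(\KK(t))$ is $\ll(d(t)h(t))^\kappa$. So is the inverse of the least positive N\'eron--Tate height on that group. By \cite[Theorem E]{Masser88}, the relations among the $R_i(t)$ are generated by vectors bounded polynomially in these quantities.
\end{proof}

We also need the following consequence of the theory of linear forms in elliptic logarithms. We refer to David \cite{David} for archimedean places and to Gaudron \cite{Gaudron} for finite ones.

\begin{thm}\label{baker}
Let $E/\KK$ be an elliptic curve, let $Q_1,\dots,Q_r\in E(\KK)$, and let $\nu$ be a place of $\KK$. There is $c>0$ such that each non-zero point $\sum a_iQ_i$, $a\in\Z^r$, has $\nu$-adic distance at least $\exp(-c(\log3|a|)^c)$ from the origin.
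\end{thm}

\section{A height bound}\label{heights}

\begin{prop}\label{heightprop}
Let $t$ be multiplicative or additive. Then $h(t)\ll(\log3d(t))^\kappa$. If $\cE$ is non-isotrivial, then $h(t)\ll1$.
\end{prop}

Since $\Gamma_t\neq0$, the second assertion is Silverman's specialization theorem \cite[Theorem C]{Silverman}. We therefore assume in this section that $\cE=E\times S$. The sections $R_i$ extend to morphisms $\oS\to E$, so $z^*\cP_\beta$ extends to $\oS$. The divisor $\operatorname{div}(x_\xi)$ is taken with respect to this extension and is supported on $\oS\setminus S$. If $\phi\in\Gamma_t$ is non-zero, then $\phi(z)$ is non-constant, because it is non-zero and vanishes at $t$.

\begin{lem}\label{proximity}
Fix $\fc\in\oS\setminus S$ and a place of $\KK$. If $\phi\in\Gamma_t$ is non-zero, then $\lambda_{\fc,\nu}(t)\ll(\log3|\phi|)^\kappa$ for every place $\nu$ of $\KK(t)$ above the given one.
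\end{lem}

\begin{proof}
Write $\phi=\sum a_i\phi_i$, $R=\phi(z)$ and $y=y_\fc$. Let $\ell_i\in y\KK[[y]]$ be the formal logarithm of $R_i-R_i(\fc)$. These series converge on a fixed $\nu$-adic disc around $\fc$. Put $\ell=\sum a_i\ell_i$. We may assume that $t$ lies in this disc and that $|\phi|\,|y(t)|_\nu$ is smaller than a suitable constant, since otherwise there is nothing to prove. Then
\[
-R(\fc)=\exp_E\bigl(\ell(y(t))\bigr),\qquad|\ell(y(t))|_\nu\ll|\phi|\,|y(t)|_\nu .
\]
If $R(\fc)\neq0$, the claim follows from Theorem \ref{baker} for the fixed points $R_i(\fc)$.

If $R(\fc)=0$, then $\ell(y(t))=0$, because $\exp_E$ is injective near $0$. The series $\ell$ is non-zero, as $R$ is non-constant. It lies in a fixed finite-dimensional space, so its order $k$ is bounded. Its leading coefficient $b\in\KK$ thus has height $\ll\log3|\phi|$. The remaining terms contribute $O(|\phi|\,|y(t)|_\nu^{k+1})$. Hence $|y(t)|_\nu\gg|b|_\nu/|\phi|$, and Liouville's inequality finishes the proof.
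\end{proof}

Let $J$ be the Jacobian of $\oS$, and let $j\colon\oS\to J$ be the Abel--Jacobi map for a fixed base point $o$. Every morphism $\oS\to E$ is uniquely of the form $Pj+\gamma$, with $P\in\Hom(J,E)$ and $\gamma\in E(\QQ)$. We call $P$ its \emph{linear part}. Its degree $PP^\vee$ is a positive definite quadratic form in $P$.

\begin{lem}\label{nodivisor}
Let $\phi\in\Gamma_t$ be non-zero, and let $\xi=(\chi,\phi\otimes\psi)\in\Xi$ satisfy $\chi\neq0$ and $x_\xi(t)=1$. Suppose that $\operatorname{div}(x_\xi)=0$. Then the linear parts of $\phi(z)$ and $\psi(z)$ are linearly independent over $\End(E)$, and $h(t)\ll1$.
\end{lem}

\begin{proof}
We work modulo torsion. Write $\phi(z)=Pj+\gamma$, so that $P\neq0$, and let $Q_0$ be the linear part of $\psi(z)$. The bundle $z^*\cP_{\phi\otimes\psi}$ is trivial on $\oS$. Its degree is $\pm(PQ_0^\vee+Q_0P^\vee)$, so the element
\[
\theta=Q_0P^\vee/PP^\vee\in\End(E)\otimes\Q
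\]
satisfies $\theta+\overline\theta=0$. By \eqref{class}, the bundle $\cP_E^{\otimes2}$ is trivial on the graph of $\theta$. Put $\psi'=\psi-\theta\phi$ and write $\psi'(z)=Qj+\gamma'$. Then $QP^\vee=0$, and $z^*\cP_{\phi\otimes\psi'}$ is zero in $\operatorname{Pic}(\oS)\otimes\Q$. Expanding this class by bilinearity, we obtain
\begin{equation}\label{jac}
P^\vee\gamma'+Q^\vee\gamma=\pm\,b(P,Q)\quad\text{in }J(\QQ)\otimes\Q .
\end{equation}
Here $b(P,Q)$ is the class of $(Pj,Qj)^*\cP_E$ minus its degree times $o$. The map $b$ is $\Z$-bilinear and depends only on the fixed data.

Suppose that $Q=0$. Then \eqref{jac} gives $\gamma'=0$, so $\psi'=0$ and $\psi=\theta\phi$. Hence $L_\chi^{\otimes2}$ is trivial on $\cZ$. Its trivialization comes from the graph of $\theta$ in $E^2$, and so extends over $\oS$. The unit $x_\chi^{\otimes2}$ therefore has divisor $0$ and is constant. By Lemma \ref{factor}(b), its value at $t$ is a root of unity. Thus $\chi\in M^{\mathrm{gen}}$, contrary to \eqref{noribet}. So $Q\neq0$. Together with $QP^\vee=0$, this proves the first assertion.

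Let $\|\cdot\|$ denote the square root of a N\'eron--Tate height. Applying $Q$ to \eqref{jac} gives $(QQ^\vee)\gamma=\pm Q\,b(P,Q)$. Hence $|Q|^2\|\gamma\|\ll|Q|^2|P|$. Since $Pj(t)=-\gamma$, we find $\|Pj(t)\|\ll|P|$.

On the other hand, as $h(t)\to\infty$, the quadratic forms $P\mapsto\|Pj(t)\|^2/h(t)$ on $\Hom(J,E)$ converge to a positive multiple of the degree \cite[\S5.2]{SerreMW}. So $\|Pj(t)\|^2\gg|P|^2h(t)$ once $h(t)$ is large, uniformly in $P$. This bounds $h(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heightprop}]
Choose $\phi=\sum a_i\phi_i\in\Gamma_t$ as in Lemma \ref{smallrelation}. We construct a finite set $\Sigma$ of places of $\KK$, independent of $t$, such that either $h(t)\ll1$ or
\begin{equation}\label{integral}
\sum_{\nu\nmid\Sigma}n_\nu\lambda_{\fc,\nu}(t)\ll\log3|\phi|\qquad\text{for some }\fc\in\oS\setminus S .
\end{equation}
This suffices. Indeed, \eqref{weil}, \eqref{integral} and Lemma \ref{proximity} give
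\[
h(t)\ll(\log3|\phi|)^\kappa\ll\bigl(\log3d(t)h(t)\bigr)^\kappa,
\]
which implies the assertion.

Let $\Sigma$ contain the archimedean places. Take it so large that $\oS$ and $E$ have smooth proper models over the $\Sigma$-integers and that the $R_i$ extend to these models. We also arrange that the points $\fc$ extend to disjoint sections with local equations $y_\fc$. Outside $\Sigma$ we use the local heights defined by the model.

\emph{Multiplicative points.} Enlarge $\Sigma$ so that, for $\xi$ in a basis of $\Xi$, the divisor of $x_\xi$ on the model has no vertical component. At a place of good reduction, the canonical metric is the one given by the model. Therefore
\[
g_{\xi,\nu}(t)=\sum_\fc\ord_\fc(x_\xi)\,\lambda_{\fc,\nu}(t)\qquad(\xi\in\Xi,\ \nu\nmid\Sigma),
\]
and at most one term on the right is non-zero.

Take $\xi=(\chi,\phi\otimes\psi)$ with $\chi\neq0$ and $x_\xi(t)=1$. Then the left-hand side vanishes. If $\ord_\fc(x_\xi)\neq0$ for some $\fc$, the sum in \eqref{integral} is zero. Otherwise, Lemma \ref{nodivisor} gives $h(t)\ll1$.

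\emph{Additive points.} The projection $E^\natural\to E$ is a $\Ga$-torsor, so it is Zariski-locally trivial. For each $\fc$ we can thus write
\[
\phi_i^\natural(\tilde z)=\tilde R_{i,\fc}+f_{i,\fc},
\]
where $\tilde R_{i,\fc}$ is a rational map $\oS\dashrightarrow E^\natural$ regular at $\fc$, and $f_{i,\fc}\in\KK(S)$ is viewed as a map to $\Ga\subset E^\natural$. Enlarge $\Sigma$ so that the extension $E^\natural$ spreads out over the $\Sigma$-integers and the $\tilde R_{i,\fc}$ are regular along the section $\fc$. We also arrange that a fixed power of $y_\fc$ makes each $f_{i,\fc}$ regular along this section.

Since $\phi(z)$ is non-constant, the pull-back $H^1(E,\mathcal O)\to H^1(\oS,\mathcal O)$ is injective. Hence $\phi(z)$ does not lift to a morphism $\oS\to E^\natural$. So for some $\fc$ the function $f=\sum a_if_{i,\fc}$ has a pole at $\fc$. Write
\[
f=y_\fc^{-k}(b+b_1y_\fc+\cdots),\qquad k\geq1,\quad b\neq0 .
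\]
The coefficients are $\Sigma$-integers, and $b$ has height $\ll\log3|\phi|$.

Let $\nu\nmid\Sigma$ be a place with $\lambda_{\fc,\nu}(t)>0$, so that $\lambda_{\fc,\nu}(t)=-\log|y_\fc(t)|_\nu$. The points $\tilde R_{i,\fc}(t)$ are $\nu$-integral. Since $t$ is additive, $f(t)=-\sum a_i\tilde R_{i,\fc}(t)$, and so $|f(t)|_\nu\leq1$. If we had $|y_\fc(t)|_\nu<|b|_\nu$, then $|f(t)|_\nu=|b|_\nu|y_\fc(t)|_\nu^{-k}>1$. Therefore $\lambda_{\fc,\nu}(t)\leq-\log|b|_\nu$. Summing over $\nu$ gives \eqref{integral}.
\end{proof}

\section{Unlikely intersections above an elliptic relation}\label{counting}

By Proposition \ref{heightprop} and Northcott's theorem, Proposition \ref{key} follows once $d(t)$ is bounded. The scheme $\cE$ is again either constant or non-isotrivial.

\subsection{Complexity estimates}

\begin{lem}\label{complexity}
Let $t$ be multiplicative or additive. There is a non-zero $\phi\in\Gamma_t$ with $|\phi|\ll d(t)^\kappa$. If $t$ is multiplicative, there is also $\xi=(\chi,\phi\otimes\psi)\in\Xi$ with $\chi\neq0$, $x_\xi(t)=1$ and $|\chi|,|\psi|\ll d(t)^\kappa$.
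\end{lem}

\begin{proof}
The first assertion follows from Lemma \ref{smallrelation} and Proposition \ref{heightprop}. The lattice
\[
\Xi_\phi=\{(\chi,\psi)\in\Z^n\times\Gamma:(\chi,\phi\otimes\psi)\in\Xi\}
\]
is the preimage of a fixed lattice under a linear map with coefficients $\ll|\phi|$. It therefore has a basis of norm $\ll d(t)^\kappa$.

The map $(\chi,\psi)\mapsto x_{(\chi,\phi\otimes\psi)}(t)$ is a homomorphism $\Xi_\phi\to\KK(t)^\times$. By \eqref{norms}, it sends this basis to numbers of height $\ll d(t)^\kappa$. By \cite[Theorem $\Gm$]{Masser88}, the multiplicative relations among a bounded number of algebraic numbers are generated by vectors bounded polynomially in their heights and in the degree of their field. So the kernel is generated by vectors of norm $\ll d(t)^\kappa$. If $t$ is multiplicative, one of these generators has $\chi\neq0$.
\end{proof}

\subsection{Uniformization and definability}\label{definability}

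Let $\Lambda=\Z+\Z\tau$, with its standard symplectic form $\langle\cdot,\cdot\rangle$. For a suitable identification of $\C/\Lambda$ with its dual, the complement of the zero section in its Poincar\'e bundle is the quotient of $\C^3$ by the maps
\begin{equation}\label{heis}
\begin{aligned}
A_\mu(u,v,w)&=(u+\mu,\ v,\ w+m_2v),\\
B_\mu(u,v,w)&=(u,\ v+\mu,\ w+m_2u),
\end{aligned}
\qquad\mu=m_1+m_2\tau\in\Lambda,
\end{equation}
and by $w\mapsto w+1$; see \cite{BE}. The two partial group laws add $(u,w)$ for fixed $v$, and $(v,w)$ for fixed $u$. The trivialization over $\{0\}\times\C/\Lambda$ is given by the points $(0,v,0)$. The universal vector extension of $\C/\Lambda$ is $(\Lambda\otimes\C)/\Lambda=\C^2/\Z^2$.

On a simply connected subset $U\subset S(\C)$, choose a holomorphic period ratio $\tau$ for $\cE$ and logarithms $u_i$ of the $R_i$. The point $(u_i,u_j,0)$ defines a frame $e_{ij}$ of $(R_i,R_j)^*\cP_\cE$. For $\xi=(\chi,\beta)\in\Xi$, write
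\[
x_\xi=\exp(2\pi\sqrt{-1}\,w_\xi)\bigotimes e_{ij}^{\otimes\beta_{ij}} .
\]
We choose the holomorphic functions $w_\xi$ on a basis of $\Xi$ and extend them linearly. In the same way, we obtain a logarithm $u_\phi$ of $\phi(z)$ and a logarithm $\tilde u_\phi\colon U\to\C^2$ of $\phi^\natural(\tilde z)$, both linear in $\phi$.

Let $\xi=(\chi,\phi\otimes\psi)$ and $t\in U$. The conditions $\phi(z(t))=0$ and $x_\xi(t)=1$ say that
\begin{equation}\label{eqM}
u_\phi(t)=b_1+b_2\tau(t),\qquad w_\xi(t)=b_0+b_2u_\psi(t)
\end{equation}
for some $b\in\Z^3$. The condition $\phi^\natural(\tilde z(t))=0$ says that
\begin{equation}\label{eqA}
\tilde u_\phi(t)=(b_1,b_2)
\end{equation}
for some $b\in\Z^2$. In that case $u_\phi(t)=b_1+b_2\tau(t)$ as well, provided the logarithms are chosen compatibly.

We now fix finitely many such sets $U$. Together they will contain at least half of the conjugates over $\KK$ of every multiplicative or additive point.

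If $\cE$ is non-isotrivial, these points have bounded height. So a fixed compact subset of $S(\C)$ contains at least half of the conjugates of each of them. We cover it by finitely many closed coordinate discs.

If $\cE$ is constant, we cover all of $S(\C)$ by finitely many closed coordinate discs and sectors with vertices at the points $\fc$. Near such a point, $\tau$ is constant, $u_\phi$ is holomorphic and $\tilde u_\phi$ is meromorphic. The function $w_\xi$ differs from $(2\pi\sqrt{-1})^{-1}\ord_\fc(x_\xi)\log y_\fc$ by a holomorphic function.

In both cases, all these functions are definable on each $U$ in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. Moreover, $\tau$ stays in a compact subset of the upper half-plane, and
\begin{equation}\label{sizes}
|u_\phi|\ll|\phi|,\qquad|\operatorname{Re}w_\xi|\ll|\xi|\qquad\text{on }U.
\end{equation}

\subsection{Monodromy}

We use Manin's theorem in the following form \cite{Andre}. Suppose that $\cE$ is non-isotrivial, and take $k$ linearly independent sections. Then the monodromy group of the periods together with their logarithms is Zariski dense in $(\C^2)^k\rtimes\SL_2(\C)$.

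If $\cE$ is constant, take $k$ sections whose linear parts are independent over $\End(E)$. They define a surjection $J\to E^k$. So the monodromy of their logarithms is a subgroup of finite index in $\Lambda^k$.

\begin{lem}\label{transc}
Let $t_0\in S(\QQ)$, and let $\phi\in\Gamma_{t_0}$ be non-zero.
\begin{enumerate}
\item[(a)] The function $u_\phi$ is transcendental over $\C(\tau)$. The two components of $\tilde u_\phi$ are algebraically independent over $\C$.
\item[(b)] If $\xi=(\chi,\phi\otimes\psi)\in\Xi$ satisfies $\chi\neq0$ and $x_\xi(t_0)=1$, then $w_\xi$ is transcendental over $\C(\tau,u_\phi,u_\psi)$.
\end{enumerate}
\end{lem}

\begin{proof}
The Zariski closure of the image of a multivalued holomorphic map is stable under its monodromy group. If this group acts through an algebraic group, the image closure is also stable under the Zariski closure of the monodromy group.

For the logarithm of $\phi(z)$, that Zariski closure contains all translations by $\Lambda\otimes\C$, by the facts just recalled. The monodromy of $\tilde u_\phi$ is given by the same affine maps. This proves (a).

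For (b), the monodromy of $(\tau,u_\phi,u_\psi,w_\xi)$ lies in $N\rtimes\SL_2(\C)$. Here $N$ is the Heisenberg group generated by the maps \eqref{heis} with $m_1,m_2\in\C$, and $\SL_2$ acts by
\[
(\tau,u,v,w)\longmapsto\Bigl(\frac{a\tau+b}{c\tau+d},\ \frac u{c\tau+d},\ \frac v{c\tau+d},\ w-\frac{cuv}{c\tau+d}\Bigr).
\]
The centre of $N$ consists of the translations in $w$. It suffices to show that the Zariski closure $\Pi$ of the monodromy group contains a non-trivial element of this centre. A direct computation shows that the commutator of $A_\mu B_{\rho}$ and $A_{\mu'}B_{\rho'}$ translates $w$ by
\begin{equation}\label{comm}
\pm\bigl(\langle\mu,\rho'\rangle-\langle\mu',\rho\rangle\bigr).
\end{equation}

Suppose that $\cE$ is constant. A small loop around $\fc$ fixes $u_\phi$ and $u_\psi$, and adds $\ord_\fc(x_\xi)$ to $w_\xi$. So we are done unless $\operatorname{div}(x_\xi)=0$. In that case, Lemma \ref{nodivisor} shows that the pairs $(\mu,\rho)$ occurring in the monodromy form a subgroup of finite index in $\Lambda^2$. The form \eqref{comm} does not vanish on such a subgroup.

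Suppose that $\cE$ is non-isotrivial and $\psi\neq0$. By Manin's theorem, the image of $\Pi\cap N$ in $(\Lambda\otimes\C)^2$ is everything if $\phi$ and $\psi$ are independent. If $\psi=e\phi$ with $e\in\Q^\times$, it is the set of pairs $(\mu,e\mu)$, on which \eqref{comm} equals $\pm2e\langle\mu,\mu'\rangle$. In both cases we find a non-trivial commutator.

Suppose finally that $\cE$ is non-isotrivial and $\psi=0$. Then $L_\chi$ is trivial, $u_\psi=0$, and $x_\xi$ is a unit on $S$ with $x_\xi(t_0)=1$. By \eqref{noribet}, it is non-constant. It thus has a zero on $\oS$, so $w_\xi$ has non-trivial monodromy. Now $\Pi$ is a subgroup of the direct product $(\C^2\rtimes\SL_2(\C))\times\C$ that surjects onto both factors. The first factor is perfect, so the derived group of $\Pi$ equals it. Hence $\Pi$ is the whole product.
\end{proof}

\subsection{O-minimal counting}

We need the following case of \cite[Corollary 7.2]{HP}, a refinement of the Pila--Wilkie theorem.

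\begin{lem}\label{pw}
Let $(W_a)_a$ be a definable family of subsets of $\R^k\times\R^2$, and let $\epsilon>0$. There is $c>0$ with the following property. Let $B\geq1$, and suppose that for more than $cB^\epsilon$ points $t\in\R^2$ there is $b\in\Z^k$ with $|b|\leq B$ and $(b,t)\in W_a$. Then $W_a$ contains a continuous definable path whose projection to $\R^k$ is semialgebraic and whose projection to $\R^2$ is non-constant.
\end{lem}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{key}]
Extend $u_\phi$, $\tilde u_\phi$ and $w_\xi$ linearly to real values of $\phi$ and $\xi$, and let $b$ be real. For each $U$, equations \eqref{eqM} define a definable family of subsets of $\R^3\times U$ with parameters $(\phi,\psi,\xi)$. Equation \eqref{eqA} defines a family of subsets of $\R^2\times U$ with parameter $\phi$.

Let $t_0$ be multiplicative or additive, and put $d=d(t_0)$. Choose $\phi$, and in the multiplicative case $\xi$, by Lemma \ref{complexity}. All conjugates of $t_0$ over $\KK$ satisfy the same relations. One of the sets $U$ contains $\gg d$ of them. By \eqref{sizes}, each of these satisfies \eqref{eqM} or \eqref{eqA}, respectively, with an integer vector $b$ of norm $\ll d^\kappa$. Apply Lemma \ref{pw} with $\epsilon=1/(2\kappa)$. If $d$ is large, we obtain a path $(b,t)$ along which these equations hold.

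Restrict to an open interval on which the path is real analytic and $t$ is non-constant. The components of $b$ generate a field $\C(b)$ of transcendence degree at most $1$. Holomorphic functions near the arc traced by $t$ embed into the ring of real analytic functions on the interval. Hence algebraic relations may be tested along the path.

In the additive case, \eqref{eqA} makes the components of $\tilde u_\phi$ algebraically dependent. This contradicts Lemma \ref{transc}(a).

In the multiplicative case, $u_\phi$ lies in $\C(\tau,b)$ and is transcendental over $\C(\tau)$. So $b$ is algebraic over $\C(\tau,u_\phi)$. By the second equation in \eqref{eqM}, the function $w_\xi$ is then algebraic over $\C(\tau,u_\phi,u_\psi)$. This contradicts Lemma \ref{transc}(b).

Thus $d$ is bounded, and the proposition follows.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{torsorthm}}

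The group $M^{\mathrm{gen}}$ is saturated in $\Z^n$ and contained in every $M^{(t)}$. Replacing $\Z^n$ by a complement of it, we may assume \eqref{noribet}. By Theorem \ref{bc}, we may ignore the points with $\codim\cZ^{(t)}\geq2$.

Suppose that $\cZ^{(t)}=\cZ$ and $\rk M^{(t)}\geq2$. Let $M_0$ be the lattice of $\chi$ for which $L_\chi^{\otimes2}$ is trivial. By \eqref{noribet}, the units $x_\chi^{\otimes2}$, for $\chi$ in a basis of $M_0$, are multiplicatively independent. Since $M^{(t)}\subseteq M_0$, their values at $t$ satisfy two independent relations. Theorem \ref{maurin} leaves finitely many $t$.

Suppose that $\codim\cZ^{(t)}=1$ and $M^{(t)}\neq0$. Up to isogeny, $\cZ$ has only finitely many elliptic quotients. After a finite base change, we may choose representatives that are constant or non-isotrivial. Let $\cE$ be the one isogenous to $\cZ/\cZ^{(t)}$. Then $\Gamma_t\neq0$, and every non-zero $\phi\in\Gamma_t$ satisfies $(\ker\phi)^0=\cZ^{(t)}$.

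For such a $\phi$, Lemma \ref{factor} gives $\xi=(\chi,\phi\otimes\psi)\in\Xi$ with $\chi\neq0$ such that $x_\xi(t)$ is a root of unity. Multiplying $(\chi,\psi)$ by its order, we get $x_\xi(t)=1$. So $t$ is multiplicative, and Proposition \ref{key} applies. \qed

\subsection{Proof of Theorem \ref{addthm}}

We take $n=0$ in Subsection \ref{setup}. Suppose that $\phi_0^\natural(\tilde z(t))=0$ for a homomorphism $\phi_0$ as in the theorem. Then $\cZ^{(t)}\subseteq\ker\phi_0$. By Theorem \ref{bc}, we may assume that both have codimension $1$. After composing with an isogeny, $\phi_0$ maps to one of the finitely many schemes $\cE$ chosen above.

Any $\phi\in\Gamma_t$ kills $\cZ^{(t)}$. So $m\phi=\theta\phi_0$ for some $m\geq1$ and $\theta\in\End(\cE)$. Hence $\phi^\natural(\tilde z(t))$ is a torsion point of $\Ga\subset\cE_t^\natural$, and so it is zero. Thus $t$ is additive, and Proposition \ref{key} applies. \qed

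\subsection{Proof of Theorem \ref{mainthm}: finiteness}

Suppose that $s$ is not exceptional. Let $q_1,\dots,q_n$ be the classes $q_\chi$ of the coordinate characters of $T$. For a suitable $m\geq1$, the section $z=m(p,q_1,\dots,q_n)$ lies in, and generates, an abelian subscheme $\cZ\subseteq\cA\times_S(\cA^\vee)^n$. The projection $\cZ\to\cA$ is surjective, because $p$ generates $\cA$. Define
\[
\pi_\chi\colon\cZ\to\cA\times_S\cA^\vee,\qquad(a,b_1,\dots,b_n)\mapsto\Bigl(a,\sum\chi_ib_i\Bigr).
\]
We apply Theorem \ref{torsorthm} with $L_\chi=\pi_\chi^*\cP$ and $x_\chi=s_\chi^{\otimes m^2}$, and discard the finitely many $t$ at which its inequality fails.

The group $\cG/T$ is a vector extension of $\cA$ whose generic fibre has no quotient $\Ga$. After shrinking $S$, it is therefore a quotient of $\cA^\natural$, and the image of $s$ lifts to some $\tilde p\in\cA^\natural(S)$. We also discard the finitely many $t$ given by Theorem \ref{addthm} for $\tilde p$.

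Suppose that one of the remaining points satisfies $s(t)\in H$, where $H\subseteq\cG_t$ is as in the definition of $\cG^{[2]}$. Let $\cB$ be the abelian subscheme whose fibre is the image of $H^0$. An algebraic subgroup of $T\times V$ is a product of subgroups of the two factors. Hence
\[
2\leq\codim H=k_A+k_T+k_V,
\]
where $k_A$, $k_T$ and $k_V$ are the codimensions of $\cB$ in $\cA$, of $H\cap T$ in $T$, and of $H\cap V$ in $V$. Since $\cZ^{(t)}$ projects into $\cB$, we have $\codim\cZ^{(t)}\geq k_A$.

The characters trivial on $H\cap T$ form a lattice $M_H$ of rank $k_T$. For $\chi\in M_H$, the image of $H^0$ in $(\cG_\chi)_t$ meets $\Gm$ trivially. It thus defines a splitting over $\cB_t$, and it contains a multiple of $s_\chi(t)$. By Lemma \ref{splitting}, $s_\chi(t)$ is torsion along $\cB_t\times\cB_t^\perp$. It follows that
\begin{equation}\label{iso}
\pi_\chi(\cZ^{(t)})\subseteq\cB\times_S\cB^\perp
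\end{equation}
and that $M_H\subseteq M^{(t)}$.

We claim that $M_H\cap M^{\mathrm{gen}}=0$. Suppose that $\chi\neq0$ lies in both. Then $\pi_\chi(\cZ)$ is isotropic for the non-degenerate class of $\cP$, so its dimension is at most that of $\cA$. It also surjects onto $\cA$. It is therefore the graph of some $\alpha\in\Hom(\cA,\cA^\vee)\otimes\Q$ with $\alpha^\vee=-\alpha$, and (E1) holds.

We have $\alpha\neq0$. Otherwise $\cG_{k\chi}$ would split for some $k\geq1$, and the $\Gm$-coordinate of $s_{k\chi}$ would be a root of unity, although $s$ generates $\cG$.

Let $\cB'\subseteq\cB$ be the projection of $\cZ^{(t)}$ to $\cA$. By \eqref{iso},
\[
\alpha(\cB')\subseteq\cB^\perp\subseteq\cB'^\perp .
\]
As $\alpha\neq0$, this forces $\cB'\neq\cA$. Since $\codim\cZ^{(t)}\leq1$, the codimension of $\cB'$ is exactly $1$, and (E2) holds for $\cB'$. The image of $p$ in $\cA/\cB'$ has infinite order but is torsion at $t$, which gives (E3). So $s$ is exceptional, a contradiction. This proves the claim.

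Theorem \ref{torsorthm} now gives $k_A+k_T\leq1$, and so $k_V\geq1$. The group $G'=\cG_t/(H^0+T)$ is an extension of $(\cA/\cB)_t$ by a vector group of dimension $k_V$. It is a quotient of $\cA_t^\natural$, so it has no quotient $\Ga$. It is therefore a quotient of $(\cA/\cB)_t^\natural$, and $1\leq k_V\leq k_A\leq1$. Hence $G'=(\cA/\cB)_t^\natural$.

The map $\cA_t^\natural\to G'$ lifts the projection $\phi\colon\cA\to\cA/\cB$, so it equals $\phi^\natural$. The image of $s(t)$ in $G'$ is torsion. Thus $(k\phi)^\natural(\tilde p(t))=0$ for some $k\geq1$. But all such $t$ were discarded. This proves finiteness. \qed

\subsection{Proof of Theorem \ref{mainthm}: exceptional sections}

Let $\chi$, $\alpha$ and $\cB$ satisfy (E1)--(E3). A non-constant section of an elliptic scheme has infinitely many torsion values; see \cite[Chapter 3]{Zannier}. So there are infinitely many $t\in S(\QQ)$ for which a multiple of $p(t)$ lies in $\cB_t$.

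Fix such a $t$. By (E1), $s_\chi(t)$ is torsion along the graph of $\alpha|_{\cB_t}$. By (E2), it is then torsion along $\cB_t\times\cB_t^\perp$. Replacing $\chi$ by a multiple, we may assume that $q_\chi(t)\in\cB_t^\perp$. By Lemma \ref{splitting}, $s_\chi(t)$ lies in $[k]^{-1}\sigma(\cB_t)$ for some $k\geq1$. The preimage of this group in $\cG_t$ has codimension $2$, and its identity component maps onto $\cB_t$. Hence $s(t)\in\cG^{[2]}$. \qed

\subsection{Proof of Corollary \ref{pell}}

We choose a modulus $\mathfrak m$ on the curve $Y^2=D_0(X)$. If $D$ has a root of multiplicity at least $3$, let $\mathfrak m$ be twice a point above it. Otherwise, let $\mathfrak m$ be the sum of the two points above $a_0$. In both cases $D_1Y$ vanishes along $\mathfrak m$. The generalized Jacobian $J_{\mathfrak m}$ is $E^\natural$ in the first case. In the second, it is the extension of $E$ by $\Gm$ with class $\pm[a_0]$; see \cite{SerreAG}.

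The $r$ divisors defining $[\infty]$ and the classes $[a]$ of the roots of $F$ give a point $s\in J_{\mathfrak m}^r$. After a finite base change and shrinking, these data spread out over $S$. The group $J_{\mathfrak m}^r$ has no non-trivial linear quotient, and the image of $s$ generates $E^r$. So $s$ generates $J_{\mathfrak m}^r$.

The section $s$ is not exceptional. In the first case there is no torus. In the second, all coordinates of $q_\chi$ are multiples of $[a_0]$, so (E1) would give an antisymmetric rational matrix $\alpha$ of rank $1$. There is no such matrix.

Now let $A^2-D_tB^2=F_t$ with $B\neq0$, where we may assume that $D_t$ and $F_t$ are coprime. Then $A$ does not vanish at the roots of $D_t$. The function
\[
f=\frac{A+BD_{1,t}Y}{A-BD_{1,t}Y}
\]
is therefore non-constant and congruent to $1$ modulo $\mathfrak m_t$. Its divisor changes sign under $Y\mapsto-Y$ and is supported above $\infty$ and the roots of $F_t$. So the coordinates of $s(t)$ satisfy a non-trivial relation with integer coefficients. This relation defines a flat subgroup scheme of $J_{\mathfrak m}^r$ of codimension $2$, and Theorem \ref{mainthm} applies. \qed

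\end{document}
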